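\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ori}{\mathbin{\overset{\leftarrow}{\times}}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator*{\holim}{holim}

\numberwithin{equation}{section}
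\theoremstyle{plain}
\newtheorem{theorem-main}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Plants and monogenic function fields]{Plants and the Cohen--Lenstra Moments of Monogenic Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the function fields defined by a monic polynomial of fixed degree $r$ with coefficients in $\F_q[t]$. Let $G$ be an abelian group of order prime to $2r$, and let $q$ be large in terms of $r$ and $G$. We prove that the average number of surjections from the class group onto $G$ is the one predicted by the Cohen--Lenstra heuristics, with a power saving. For $r\geq 3$, these fields form a thin family whose parameter space is not a Hurwitz space.

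Sections~\ref{plants} to~\ref{monodromy} study clusters of branch points, called plants, over the space of polynomials. In Sections~\ref{covers} to~\ref{application}, we deduce a stability theorem for spaces of abelian covers from a property of their zeroth cohomology near a single plant, and we count points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many averages in the arithmetic of function fields are point counts on a sequence of moduli spaces, and their limits are governed by stable cohomology. The model case is the heuristic of Cohen and Lenstra \cite{CL} for class groups, which was carried over to function fields in \cite{FW}. It predicts that the average number of surjections from the class group onto a fixed abelian group $G$ is $1$. If $\F_q$ contains roots of unity of the relevant orders, this value has to be replaced by $\#(\wedge^2G)[q-1]$, cf.~\cite{Gar}, \cite{LST}.

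When $q$ tends to infinity first, such statements follow from the monodromy of the family, cf.~\cite{Ach}. The known results for fixed $q$ come from Hurwitz spaces, whose points are all covers of a given type (\cite{EVW}, \cite{LL1}, \cite{LL2}).

The most direct way to produce a field, however, is to write down a monic polynomial, and fields of this kind can behave differently. Over $\Z$, their class groups have more $2$-torsion than the heuristics predict (\cite{BHS}, \cite{Sia}), in contrast to the fields given by binary forms of odd degree (\cite{HSV}). This raises the problem of whether the heuristics hold for monogenic fields at the other primes. In degree at least three, no such average was known, to our knowledge, either over $\Z$ or over a fixed ring $\F_q[t]$. In this paper, we solve the problem for the moments over $\F_q[t]$, for large $q$ and all odd primes not dividing the degree.

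\subsection*{Polynomials and curves}
Fix $r\geq2$. For $d\geq 1$, let $W=W_d$ be the affine space of polynomials
$$
F=x^r+F_1(t)x^{r-1}+\ldots+F_r(t),\qquad \deg F_a\leq ad.
$$
The equation $F=0$ defines a projective curve $C_F$ in the total space of $\cO(d)$, with a map of degree $r$ to $\PP^1$. Let $U=U_d\subset W$ be the open set where $C_F$ is smooth. Its genus is then $g=(r-1)(rd-2)/2$.

A point $F\in U(\F_q)$ is a function field together with a generator of its maximal order at all places, normalized by $t^{-d}$ at infinity. We write $\Cl(F)$ for its divisor class group of degree zero, that is, the group of $\F_q$-points of the Jacobian of $C_F$.

The cover $C_F\to\PP^1$ has $r(r-1)d$ branch points. Up to translation of $x$, the polynomial has only $(r-1)(r+2)d/2+O(1)$ parameters. So for $r\geq3$, the branch points cannot move freely, and the family has codimension linear in $d$ in the Hurwitz space.

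\subsection*{Stability and moments}
The closest earlier result concerns $r=2$. It sharpens the theorem of Ellenberg, Venkatesh, and Westerland \cite{EVW}, which has an error term $O(q^{-1/2})$.

\begin{theorem*}[\textsc{Landesman--Levy}, \cite{LL1}]
Let $G$ be abelian of odd order, and let $q$ be prime to $2|G|$ and large in terms of $G$. As $f$ ranges over the monic squarefree polynomials of growing odd degree, the average number of surjections from the class group of $\F_q(t,\sqrt f)$ onto $G$ tends to $\#(\wedge^2G)[q-1]$.
\end{theorem*}

From now on, $G$ is a nontrivial finite abelian group of order prime to $2r$, and $n$ is its exponent. We call a characteristic \emph{admissible} if it is zero, or larger than $r$ and prime to $n$. Let $\Cov_{G,d}\to U_d$ be the finite \'etale cover with fiber $H^1(C_F;G)$. Let $h$ be the minimal number of generators of $G\oplus G$, and put
$$
\nu=\sum_{G'\subset G}\#\wedge^2G',\qquad a(r,G)=24(5\nu+2)(h+1)r^2.
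$$
The following theorem is proved in Section~\ref{stability}.

\begin{theorem-main}\label{thm-stable}
Over an algebraically closed field of admissible characteristic, let $X$ be a connected component of $\Cov_{G,d}$. Let $\lambda$ be a prime which is different from the characteristic and does not divide $\#\Sp_{2g}(\Z/n)$. Then pullback is an isomorphism
$$
H^i(U_d;\Q_\lambda)\overset{\sim}{\to}H^i(X;\Q_\lambda)
$$
whenever $d\geq a(r,G)(i+1)$.
\end{theorem-main}

In Section~\ref{application}, we combine it with a bound on the total degree of a zeta function.

\begin{theorem-main}\label{thm-moments}
There are constants $q_0$ and $\delta>0$, depending only on $r$ and $G$, with the following property. For every fixed $q>q_0$ of admissible characteristic,
$$
\frac1{\#U_d(\F_q)}\sum_{F\in U_d(\F_q)}\#\Sur(\Cl(F),G)=\#(\wedge^2G)[q-1]+O(q^{-\delta d})
$$
as $d\to\infty$.
\end{theorem-main}

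For example, if $\ell\nmid2r$ is prime and $q$ is large, the average size of $\Cl(F)[\ell]$ tends to~$2$. As in the case $r=2$, the bound $q_0$ depends on $G$. Hence, we obtain the distribution of the class group only up to an error which tends to zero with $1/q$ (Corollary~\ref{distribution}). We prove nothing about primes dividing $2r$.

\subsection*{Plants in stability proofs}
Building on \cite{EVW}, Tietz \cite{Tie} replaced the single arcs of the arc complex by \emph{plants}, which are clusters of branch points with a prescribed pattern. Removing plants leaves a smaller space of the same kind. With this, he showed that stability for Hurwitz spaces can be read off from their zeroth homology. We borrow his term, and our argument has similar features, although we use none of the theorems of \cite{Tie}.

In our family, a single branch point cannot be removed, but a suitable cluster can. The substitution $x\mapsto x/f(t)$ embeds $W_{d-\deg f}$ into $W_d$ and creates such a cluster at each root of $f$. These clusters are our plants.

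Two difficulties remain. First, there is no braid group action, and thus no simplicial complex whose connectivity could be proved by surgery. We replace connectivity by Artin vanishing on the linear space of polynomials with plants at fixed positions (Proposition~\ref{connectivity}). Secondly, we have no scanning map with which to compute the stable value. Instead, we let a plant shed small clusters, called \emph{seeds}, which move freely over the base. We show that the zeroth cohomology near a plant is detected on summands where the seeds carry nontrivial characters (Proposition~\ref{zeroth}). These characters kill the cohomology of the configuration space of the seeds in a linear range.

Several ingredients are known from other contexts. Lemma~\ref{configurations} is an application of Totaro's spectral sequence \cite{Tot}. Proposition~\ref{transvections} is a version modulo $n$ of results of Janssen \cite{Jan}. That invariants of Weil representations come from Lagrangian subgroups is a theme of \cite{NRS}. Perverse sheaves and Betti number bounds were used for function field sums by Sawin \cite{Saw}, and an analogue of Theorem~\ref{thm-stable} for $\mathcal M_g$ is due to Putman \cite{Put}.

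\section{Plants and spaces of plants}\label{plants}

Until the end of Section~\ref{stability}, we work over an algebraically closed field $\Bbbk$ of admissible characteristic, we assume $d\geq 3$, and we trivialize Tate twists. The coefficient field $E$ is a finite field of characteristic $\lambda$ which contains the $n$-th roots of unity. All local systems of $E$-vector spaces constructed below have monodromy of order prime to $\lambda$, so they are semisimple. We write $\Lambda$ for the local system $H^1(C_F;\Z/n)$ on $U$, with its symplectic form $\langle\ ,\ \rangle$.

The group $\Gm$ acts on $W$ with weight $a$ on $F_a$. This action lifts to the curves and contracts $W$ to the origin.

We regard $\Disc(F)$ as a binary form of degree $r(r-1)d$. If it is nonzero and has roots $\beta\in\PP^1$ of multiplicities $e_\beta$, the \emph{excess} of $F$ is $\exc(F)=\sum(e_\beta-1)$. Otherwise the excess is infinite. Singular points of $C_F$ lie over multiple roots, and $\sum_{e_\beta\geq2}e_\beta\leq2\exc(F)$. We consider the open set
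$$
W^\circ=\{F\in W\mid \exc(F)\leq d/6\}.
$$

\begin{lemma}\label{generic}
\begin{enumerate}[(i)]
\item If $2e\leq d+1$, the locus $\exc\geq e$ has codimension at least $e/2r$ in $W_d$.
\item For $F\in W^\circ$, the curve $C_F$ is integral and $C_F\to\PP^1$ has monodromy group $\mathfrak S_r$.
\item The universal curve over $W$ is smooth, and so is the variety of pairs $(F,P)$ with $P$ a singular point of $C_F$. Outside a closed subset of codimension two in $W$, the curve $C_F$ is smooth or has a single node.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\exc(F)\geq e$, then $\Disc(F)$ vanishes on a divisor $\sum m_\beta\beta$ with $m_\beta\geq2$ and $\sum(m_\beta-1)=e$. This divisor has degree at most $2e$, so the jets of $F$ along it are independent.

Consider the condition that $\Disc(F)$ vanishes to order $m\geq 2$ at a given point. It has codimension at least $2$, since the discriminant of the generic polynomial is reduced. It also has codimension at least $m/(r-1)$. Indeed, the discriminant is a polynomial of degree $r-1$ in $F_r$ with constant nonzero leading coefficient, so $F_r$ must agree with one of its roots to order $m/(r-1)$. Letting the point move, we are left with codimension at least $m/2r$. Now sum over $\beta$.

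(ii) Let $\Omega$ be an orbit of ordered pairs of distinct roots $x_i,x_{i'}$ of $F$. The product of the $x_i-x_{i'}$ over $\Omega$ is a binary form of degree $d|\Omega|>2\exc(F)$ which divides $\Disc(F)$. Thus, it vanishes at a simple root of $\Disc(F)$. The inertia there is the transposition of a pair in $\Omega$. Hence, the monodromy group contains every transposition.

(iii) The two varieties are affine space bundles over the total space of $\cO(d)$. Being singular at a given point imposes three independent conditions, and having a degenerate Hessian there imposes one more. Being singular at two given points is either impossible or imposes six independent conditions.
\end{proof}

For a monic polynomial $f\in\Bbbk[t]$ of degree $e<d$ and $F\in W_{d-e}$, put
$$
f*F=x^r+fF_1x^{r-1}+\ldots+f^rF_r\in W_d.
$$
We have $\Disc(f*F)=f^{r(r-1)}\Disc(F)$. The map $C_F\to C_{f*F}$, $x\mapsto fx$, is an isomorphism away from the roots of $f$. Over a root of multiplicity $m$ which is not a root of $\Disc(F)$, it joins the $r$ sheets in one point, with pairwise contact of order $m$.

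Put $M=2h+2$. Fix an integer $k$ with $kM<d$ and distinct points $\tau_1,\ldots,\tau_k\in\A^1$.

\begin{definition}
\begin{enumerate}[(i)]
\item A \emph{plant} at $\tau_j$ is a polynomial
$$
f_j=(t-\tau_j)^{h+2}\prod_{a=1}^h(t-s_{j,a})
$$
together with the ordered tuple of its \emph{seeds} $s_{j,1},\ldots,s_{j,h}\in\A^1$. It is \emph{closed} if all seeds equal $\tau_j$. It is \emph{dispersed} if the seeds are distinct from each other and from $\tau_j$.
\item For $J\subset\{1,\ldots,k\}$, let $Y_J$ be the variety of tuples $((f_j)_{j\in J},F)$ with $F\in W_{d-M|J|}$ such that the $f_j$ and $\Disc(F)$ are pairwise coprime and $(\prod_jf_j)*F\in W^\circ$. We call $F$ the \emph{residual polynomial}.
\end{enumerate}
\end{definition}

We regard $Y_J$ as a scheme over $W$. There are \emph{face maps} $Y_J\to Y_{J\setminus\{j\}}$ over $W$, which replace $F$ by $f_j*F$.

\begin{remark}
Over $\mathbb C$, a smooth curve near a point with a closed plant has $Mr(r-1)$ branch points near $\tau_j$, with a prescribed pattern of monodromies. The smooth curves near $Y_J$ play the role which the stabilizer of a simplex with vertex set $J$ plays in \cite{Tie}.
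\end{remark}

\subsection*{Tubes}
For a scheme $Y$ over $W$, we define the \emph{tube} $T(Y)$ as the oriented product $Y\ori_WU$, cf.~\cite[Sect.~1]{Ill}. Its points are written $y\leftarrow u$. Here, $y$ is a geometric point of $Y$ and $u$ is a geometric point of $U_{(y)}=U\times_WW_{(y)}$, where $W_{(y)}$ is the strict localization of $W$ at the image of $y$. Tubes are functorial in $Y$.

For a sheaf $\cL$ on $T(Y)$, let $K(\cL)$ be its derived direct image on $Y$. Its stalks are
$$
K(\cL)_y=R\Gamma(U_{(y)};\cL).
$$
If $\cL$ comes from $U$ and $\jmath\colon U\to W$ is the inclusion, then $K(\cL)$ is the pullback of $R\jmath_*\cL$ to $Y$. Every local system on $T(Y)$ is of this form after passing to \'etale neighborhoods in $Y$ and $W$. Tubes are only needed in order to speak of subsheaves of $\Lambda$ which are defined near $Y$.

The next lemma says that different multiple roots deform independently.

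\begin{lemma}\label{product}
Let $z\in W^\circ$, and let $\beta$ range over the multiple roots of its discriminant. There are strictly local schemes $W^\beta$, open subschemes $U^\beta\subset W^\beta$, and an essentially smooth map $W_{(z)}\to\prod_\beta W^\beta$ with the following properties.
\begin{enumerate}[(i)]
\item $U_{(z)}$ is the preimage of $\prod U^\beta$.
\item If $y\in Y_J$ lies over $z$, the strict localization of $Y_J$ at $y$ is pulled back from a product $\prod Y^\beta$. The factor $Y^\beta\to W^\beta$ records the seeds near $\beta$, and $Y^\beta=W^\beta$ if $\beta$ is not a root of a plant.
\item The monodromy of $\Lambda$ on $U_{(z)}$ factors through $\prod\pi_1(U^\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an affine coordinate $t$ at $\beta$. Over $W_{(z)}$, the discriminant has a unique monic factor $P$ which specializes to $(t-\beta)^{e_\beta}$. Let $F^\beta$ be obtained from $F$ by replacing each coefficient by its remainder modulo $P^3$. Let $W^\beta$ be the corresponding strict localization of the space of monic polynomials with coefficients of degree less than $3e_\beta$.

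At $z$, the differential of $F\mapsto F^\beta$ sends $\dot F$ to its remainder modulo $P^3$, plus a term which is divisible by $P^2$ and depends only on $\dot F$ modulo $P$. Since $\sum3e_\beta\leq d$, the map to $\prod W^\beta$ is smooth.

Let $\cO$ be the strictly local ring of $W\times\PP^1$ at $(z,\beta)$. In $\cO[x]/(F)$, the derivative $\partial F/\partial x$ divides $P$, and $F^\beta(x)$ is divisible by $P^3$. By Newton's method, $F^\beta$ has a root in this ring which is congruent to $x$ modulo $P$. By Nakayama's lemma, this root defines an isomorphism $\cO[x]/(F^\beta)\cong\cO[x]/(F)$. So the germ of the family of curves above $\beta$ is pulled back from $W^\beta$. Taking for $U^\beta$ the locus where this germ is smooth, we obtain (i).

For (ii), let $f$ be the part of the plant which specializes to a power of $t-\beta$. The condition on $F$ at $\beta$ is that $f^a$ divides $F_a$ for all $a$. The discriminants of $F$ and $F^\beta$ have the same factor $P$. If one of the two polynomials satisfies the condition, then $P=f^{r(r-1)}$ for reasons of degree, and so the other one satisfies it as well.

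Finally, nearby cycles of a family of curves with isolated singularities commute with base change \cite{Org}. Hence, the vanishing cohomology above $\beta$ and its variation maps $\operatorname{Var}_\beta(\gamma)$ are pulled back from $U^\beta$. A monodromy element $\gamma$ acts on $\Lambda$ as $1+\sum_\beta\operatorname{Var}_\beta(\gamma)$, cf.~\cite[Exp.~XIII]{SGA7}. Variations at different points compose to zero, which gives (iii).
\end{proof}

A semisimple representation of a product of finite groups is a sum of external tensor products, possibly after enlarging $E$. Thus, Lemma~\ref{product}, smooth base change, and the K\"unneth formula allow us to compute all direct images below one root $\beta$ at a time.

\section{Connectivity analysis}\label{analysis}

Let $\kappa\geq1$ be an integer, and assume that
\begin{equation}\label{size}
k>\kappa,\qquad 12kMr^2\leq d.
\end{equation}
Put $f=\prod_{j=1}^k(t-\tau_j)^M$, and consider the linear subspace $Z=f*W_{d-kM}$ of $W$. For $z=f*F\in Z$, let $J(z)$ be the set of those $j$ with $\Disc(F)(\tau_j)\neq0$. We define open subsets
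$$
O_J=\{z\in Z\mid J\subset J(z)\},\qquad Z^\circ=\{z\in Z\cap W^\circ\mid |J(z)|\geq k-\kappa\}.
$$
Taking the plants in $J$ to be closed, we obtain maps $O_J\cap Z^\circ\to Y_J$ which are compatible with the face maps.

The following result takes the place of the connectivity theorem for plant complexes.

\begin{proposition}\label{connectivity}
Let $i<\kappa$.
\begin{enumerate}[(i)]
\item For a $\Gm$-equivariant local system $\cL$ on $U$, the restriction map $H^i(U;\cL)\to H^i(Z^\circ;K(\cL))$ is injective.
\item Let $I\neq\emptyset$, let $\iota_I\colon O_I\to Z$ be the inclusion, and let $\cL$ be a $\Gm$-equivariant local system on $T(O_I)$. Then $H^i(Z^\circ;\iota_{I!}K(\cL))=0$.
\item For any bounded below complex $\cK$ on $Z^\circ$, we have
$$
R\Gamma(Z^\circ;\cK)\simeq\holim_{|J|\geq k-\kappa}R\Gamma(O_J\cap Z^\circ;\cK).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
We first check that $Z\setminus Z^\circ$ has codimension at least $\kappa+1$ in $Z$. Any $\kappa+1$ of the conditions $\Disc(F)(\tau_j)=0$ are independent. Moreover, $\exc(f*F)\leq d/12+\exc(F)$. By Lemma~\ref{generic}(i), the locus $\exc(F)>d/12$ has codimension at least $d/24r\geq\kappa+1$.

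We use three standard facts on the perverse $t$-structure \cite[Sect.~4.1]{BBD}. Direct image along an open immersion preserves ${}^pD^{\geq m}$. So does extension by zero along an affine open immersion. Restriction to the zero set of $c$ functions sends ${}^pD^{\geq m}$ to ${}^pD^{\geq m-c}$. The set $O_I$ is the complement of a hypersurface. Hence, in both (i) and (ii), the complex $\cK$ in question lies in ${}^pD^{\geq\dim Z}(Z)$. Its cohomology with supports in $Z\setminus Z^\circ$ therefore vanishes in degrees at most $\kappa$, and
$$
H^i(Z;\cK)\cong H^i(Z^\circ;\cK)\qquad\text{for }i<\kappa.
$$

On an affine space with a contracting $\Gm$-action, the cohomology of a complex with equivariant cohomology sheaves is its stalk at the origin \cite{Spr}. In (i), this identifies both $H^i(U;\cL)=H^i(W;R\jmath_*\cL)$ and $H^i(Z;\cK)$ with the same stalk. In (ii), the stalk is zero, because the origin is not in $O_I$.

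For (iii), note that for each $z\in Z^\circ$, the poset of those $J$ with $z\in O_J$ and $|J|\geq k-\kappa$ has the largest element $J(z)$.
\end{proof}

We also need a vanishing result for ordered configuration spaces.

\begin{lemma}\label{configurations}
Let $\Sigma\subset\A^1$ be open and nonempty, and let $(\rho_s)_{s\in S}$ be a finite family of local systems on $\Sigma$. Suppose that at least $m$ of them have no nonzero global sections. Then $H^i(\PConf_S(\Sigma);\boxtimes_s\rho_s)=0$ for $i<m/2$.
\end{lemma}

\begin{proof}
The $b$-th direct image of the constant sheaf along $\PConf_S(\Sigma)\subset\Sigma^S$ is a sum of constant sheaves on diagonals of codimension $b$, cf.~\cite{Tot}. Such a diagonal involves at most $2b$ of the coordinates. By the projection and K\"unneth formulas, the term $E_2^{a,b}$ of the Leray spectral sequence vanishes for $a<m-2b$.
\end{proof}

\section{Monodromy of plants}\label{monodromy}

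Let $z\in W^\circ$ and $u\in U_{(z)}$. Since $C_z$ is integral, the sequence of vanishing cycles reads
$$
0\to H^1(C_z;\Z/n)\to\Lambda_u\to\bigoplus_\beta\Phi_\beta\to0.
$$
Dually, $\Lambda=\Lambda_u$ contains the orthogonal direct sum of the \emph{vanishing lattices} $\Lambda_\beta=\Phi_\beta^\vee$. This sum is a free summand with orthogonal complement $H^1(C_z;\Z/n)$. Its radical is the kernel of the pullback from $C_z$ to the normalization. We write $\Gamma_\beta\subset\Sp(\Lambda)$ for the image of $\pi_1(U^\beta)$.

Suppose that $z$ comes from a point of $Y_J$ and that $\beta$ is a root of multiplicity $m$ of one of its plants. There is then one singular point above $\beta$, with $r$ branches and $\delta$-invariant $mr(r-1)/2$. The radical of $\Lambda_\beta$ is the module of gluing data
$$
I_\beta=(\Z/n)^r/\text{diagonal},
$$
and $\Lambda_\beta/I_\beta$ is symplectic of rank $(r-1)(mr-2)$.

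Now let a closed plant, with vanishing lattice $V$, deform to a dispersed one. Let $V_1,\ldots,V_h\subset V$ be the vanishing lattices at the seeds, and let $I_a$ be the radical of $V_a$.

\begin{lemma}\label{lattices}
The module $V$ contains a free symplectic submodule $H$ of rank $2h+2$ which is orthogonal to all $V_a$. The pairing induces a surjection $V\to\Hom(\bigoplus_aI_a,\Z/n)$.
\end{lemma}

\begin{proof}
Let $V_0$ be the vanishing lattice of the dispersed plant at $\tau_j$, with radical $I_0$. The rank of $V_0/I_0$ is at least $2h+2$, so we find $H$ inside $V_0$.

A gluing datum at the singular point of the closed plant deforms to the same gluing datum at each of the $h+1$ new singular points. Thus, the radical of $V$ is the diagonal in $I_0\oplus I_1\oplus\ldots\oplus I_h$. It follows that $I_1\oplus\ldots\oplus I_h$ embeds into the symplectic quotient of $V$, which gives the second claim.
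\end{proof}

For $v\in\Lambda$, let $T_v$ be the transvection $v'\mapsto v'+\langle v',v\rangle v$.

\begin{proposition}\label{transvections}
The group $\Gamma=\Gamma_{\tau_j}$ of a closed plant contains $T_v$ for every $v\in V$ with $\langle v,V\rangle=\Z/n$.
\end{proposition}

\begin{proof}
By Lemma~\ref{generic}(iii), the complement of $U_{(z)}$ in $W_{(z)}$ has one irreducible component for each singular point of $C_z$. By the Picard--Lefschetz formula, the inertia groups along it are generated by transvections along vanishing cycles. These cycles lie in the corresponding $\Lambda_\beta$ and are conjugate up to sign. By purity, all these transvections together generate the monodromy group. Since powers of transvections separate the prime factors of $n$, we may assume that $n$ is a power of a prime $\ell\geq3$.

\emph{The vanishing cycles at $\tau_j$ span $V$.} Let $\alpha\in\Lambda/\ell$ be orthogonal to all vanishing cycles. Let $S'\subset W_{(z)}$ be the locus of curves with at most one node, and let $\pi\colon\mathcal C\to W_{(z)}$ be the universal curve. Then $\alpha$ is a section of $R^1\pi_*\Z/\ell$ over $S'$. The complements of $S'$ and of $\mathcal C_{S'}$ have codimension at least two in regular schemes. By purity, $H^2(S';\Z/\ell)=0$, and therefore $\alpha$ lifts to
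$$
H^1(\mathcal C_{S'};\Z/\ell)=H^1(\mathcal C;\Z/\ell)=H^1(C_z;\Z/\ell).
$$
So $\alpha$ is orthogonal to $\bigoplus\Lambda_\beta$, and the claim follows from Nakayama's lemma.

Join two vanishing cycles at $\tau_j$ by an edge if their pairing is a unit. Since the form on $V/\ell$ is nonzero, one vertex, and hence every vertex, lies on an edge. The cycle $T_\delta\delta'$ is either adjacent to $\delta$ together with $\delta'$, or it is congruent to $\delta'$ modulo $\ell$. So the monodromy preserves each component of this graph, and the graph is connected. We can therefore choose vanishing cycles $\delta_1,\delta_2,\ldots$ spanning $V$, each of which, after the first, is adjacent to an earlier one.

We prove the assertion for the span of $\delta_1,\ldots,\delta_i$ by induction on $i\geq2$. For $i=2$, it holds because $\SL_2(\Z/n)$ is transitive on unimodular vectors. For the inductive step, let $V'$ be the previous span and $\delta$ the next cycle. Call $v'\in V'$ \emph{good} if $\langle v',V'\rangle=\Z/n$. It suffices to move the given vector $v$ to a good vector by an element of $\Gamma$.

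We may assume that $\langle v,\delta\rangle$ is a unit. Otherwise, $\langle v,V'\rangle=\Z/n$. Three proper subspaces do not cover $V'/\ell$, so there is a good $v'$ such that $\langle v,v'\rangle$ and $\langle v',\delta\rangle$ are units, and we replace $v$ by $T_{v'}v$.

A power of $T_\delta$ now moves $v$ into $V'$. If the result $v$ is not good, choose a good $v'$ such that $\langle v',\delta\rangle$ is a unit. As $\ell\geq 3$, there is a unit $c$ such that $\langle v+cv',\delta\rangle$ is a unit. Powers of $T_\delta$, $T_{v'}$, and $T_\delta$ move $v$ successively to $v+\delta$, to $v+\delta+cv'$, and to $v+cv'$. The last vector is good.
\end{proof}

\section{Spaces of abelian covers}\label{covers}

Let $L$ be the local system of $E$-valued functions on $\Lambda\otimes G$. Its cohomology on $U$ is that of $\Cov_{G,d}$. We use the action of a Heisenberg group on $L$.

\subsection*{Charges}
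Fix an injective character $\psi\colon\Z/n\to E^\times$. Put $\hat G=\Hom(G,\Z/n)$ and $\GG=G\oplus\hat G$. The group $\GG$ carries the symmetric form $((g,\chi),(g',\chi'))=\chi(g')+\chi'(g)$. Its tensor product with $\langle\ ,\ \rangle$ is a nondegenerate alternating form $\omega$ on $\Lambda\otimes\GG$. For $\xi=(a,b)\in(\Lambda\otimes G)\oplus(\Lambda\otimes\hat G)$ and $\varphi\in L$, put
$$
(w(\xi)\varphi)(v)=\psi\bigl(\omega(v+\tfrac a2,b)\bigr)\,\varphi(v+a).
$$
Then $w(\xi)w(\xi')=\psi(\frac12\omega(\xi,\xi'))w(\xi+\xi')$, and $\gamma w(\xi)\gamma^{-1}=w(\gamma\xi)$ for $\gamma\in\Sp(\Lambda)$. In particular, the elements $\xi$ which fix a given nonzero vector form an isotropic subgroup.

Let $I\subset\Lambda$ be free and isotropic. Then $L$ is the direct sum of eigenspaces for $I\otimes\GG$. We say that an eigenvector has \emph{charge} $c\in\Hom(I,\GG)$ if $w(v\otimes c')$ acts on it by $\psi((c(v),c'))$ for all $v\in I$ and $c'\in\GG$. Two rules follow directly from the definition of $w$.
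\begin{enumerate}[(C1)]
\item For $v'\in\Lambda$, the operator $w(v'\otimes c')$ adds $\langle\,\cdot\,,v'\rangle c'$ to the charge.
\item For $v\in I$, the transvection $T_v$ acts on vectors of charge $c$ by the scalar $\psi(-\frac12(c(v),c(v)))$.
\end{enumerate}
For (C2), write $c(v)=(g,\chi)$. A function of this charge is supported where $\langle\,\cdot\,,v\rangle=g$, and there $T_v$ is translation by $v\otimes g$.

\subsection*{Lagrangians}
A subgroup $\LL\subset\GG$ is \emph{Lagrangian} if $\LL=\LL^\perp$. Lagrangians correspond to pairs of a subgroup $G'\subset G$ and an alternating form $b$ on $G'$, via
\begin{equation}\label{lagrangians}
\LL=\{(g,\chi)\mid g\in G',\ \chi|_{G'}=b(g,\cdot)\}.
\end{equation}
Thus, there are $\nu$ of them. The group $A_\LL=\GG/\LL$ is dual to $\LL$.

Let $\theta_\LL$ be the average under $w(\Lambda\otimes\LL)$ of the delta function at $0$. It does not vanish at $0$, and it is invariant under $\Sp(\Lambda)$. The line spanned by $w(\xi)\theta_\LL$ depends only on the image $v\in\Lambda\otimes A_\LL$ of $\xi$, and we denote it by $L_{\LL,v}$. These lines belong to distinct characters of $\Lambda\otimes\LL$, so by counting dimensions, $L=\bigoplus_vL_{\LL,v}$ for each $\LL$.

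\begin{definition}
For a free summand $R\subset\Lambda$, put
$$
L_R=\sum_{\LL}\ \sum_{v\in R\otimes A_\LL}L_{\LL,v}.
$$
\end{definition}

This subspace grows with $R$ and is stable under $w(R\otimes\GG)$. For $R=0$, we obtain the constant local system $L_0$ spanned by the $\theta_\LL$.

\begin{lemma}\label{direct}
If $R^\perp$ contains a free symplectic submodule of rank $2\nu$, the sum defining $L_R$ is direct.
\end{lemma}

\begin{proof}
The submodule splits off a tensor factor of $L$. The terms belonging to $\LL$ have the form $\theta^{\otimes\nu}\otimes\varphi$, where $\theta$ is the vector $\theta_\LL$ of a hyperbolic plane. For different $\LL$, these vectors $\theta$ are not proportional, because stabilizers are isotropic. Finally, $\nu$ pairwise non-proportional vectors have linearly independent $\nu$-th tensor powers.
\end{proof}

\begin{lemma}\label{reduction}
Let $R\subset\Lambda$ be a free summand whose radical $I$ is free. Let $L'$ be the analogue of $L$ for $\Lambda'=R^\perp/I$. Then the space of vectors fixed by $R\otimes\LL$ is canonically isomorphic to
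$$
\bigoplus_{v\in\Lambda'\otimes A_\LL}L'_{\LL,v}\otimes E[\{\text{lifts of $v$ to }R^\perp\otimes A_\LL\}].
$$
The group $I\otimes\GG$ acts by translating the lifts. An element of $\Sp(\Lambda)$ which is the identity on $R^\perp$ acts trivially.
\end{lemma}

\begin{proof}
The fixed space is the sum of the $L_{\LL,\tilde v}$ with $\tilde v\in R^\perp\otimes A_\LL$. Let $\xi'\in\Lambda'\otimes\GG$ and $\tilde v$ be lifts of $v$, and choose a common lift $\xi\in R^\perp\otimes\GG$. We send $w(\xi')\theta'_\LL\otimes[\tilde v]$ to $w(\xi)\theta_\LL$. Two choices of $\xi$ differ by an element of $I\otimes\LL$, which has no effect. Changing $\xi'$ multiplies both sides by the same scalar, because the form on $R^\perp$ is pulled back from $\Lambda'$. The remaining claims are read off from this formula.
\end{proof}

\subsection*{The zeroth cohomology}
For each Lagrangian $\LL$, fix nonzero elements $c_{\LL,1},\ldots,c_{\LL,h}$ which generate it. Consider the $a$-th seed of a dispersed plant. For two distinct sheets $P,P'$ above it, the difference of the corresponding coordinates is a linear form $\epsilon_{P,P'}$ on $I_a$. The \emph{$\LL$-projector of the seed} is the projector onto the span of those vectors which are fixed by $V_a\otimes\LL$ and have one of the charges $\epsilon_{P,P'}\,c_{\LL,a}$ on $I_a$. It is a linear combination of the operators in $w(V_a\otimes\GG)$, and it is invariant under monodromy. Projectors of different seeds commute.

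We write $e_{j,\LL}$ for the product of the $\LL$-projectors of the $h$ seeds of the plant at $\tau_j$.

The invariants $L^\Gamma$ are the functions on the set of components of the cover of $U^{\tau_j}$ with fiber $\Lambda\otimes G$. The next statement is all we need to know about the cohomology near a closed plant.

\begin{proposition}\label{zeroth}
In the situation of Lemma~\ref{lattices}, the map
$$
(e_{j,\LL})_\LL\colon L^\Gamma\to\bigoplus_\LL e_{j,\LL}L
$$
is injective.
\end{proposition}

\begin{proof}
Let $0\neq\varphi\in L^\Gamma$. Let $\delta_1,\ldots,\delta_{h+1}$ be an isotropic half of a symplectic basis of $H$. Decompose $\varphi$ according to its charges $(c_1,\ldots,c_{h+1})$ on these vectors. Among the tuples which occur, choose one which generates a maximal subgroup $\mathfrak K\subset\GG$.

By Proposition~\ref{transvections}, $\Gamma$ contains $\Sp(H)$ and hence $\SL_{h+1}(\Z/n)$. Since $\mathfrak K$ has at most $h$ generators, we may therefore assume that $c_1,\ldots,c_h$ generate it. Applying (C2) to the vectors $\delta_a$ and $\delta_a+\delta_b$, we see that $\mathfrak K\subset\mathfrak K^\perp$.

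Let $\varphi'\neq0$ be the component of $\varphi$ with charges $c_1,\ldots,c_h$ on $\delta_1,\ldots,\delta_h$. By maximality, all its charges on $\delta_{h+1}$ lie in $\mathfrak K$. Thus, $\delta_{h+1}\otimes\mathfrak K^\perp$ fixes $\varphi'$.

Let $V'\subset V$ be the orthogonal complement of $\delta_1,\ldots,\delta_h$. If $v\in V'$ and $\langle\delta_{h+1},v\rangle$ is a unit, then $T_v$ lies in $\Gamma$ and fixes $\varphi'$. So $T_v\delta_{h+1}\otimes\mathfrak K^\perp$ fixes $\varphi'$, and hence so does $v\otimes\mathfrak K^\perp$. As $n$ is odd, such vectors $v$ generate $V'$. We conclude that $V'\otimes\mathfrak K^\perp$ fixes $\varphi'$ and is therefore isotropic. Since $V'$ contains a hyperbolic plane, $\mathfrak K^\perp$ is isotropic. This shows that $\LL=\mathfrak K$ is Lagrangian.

We have $V_a\subset V'$, so $\varphi'$ is fixed by each $V_a\otimes\LL$. In particular, its charges on $\bigoplus I_a$ take values in $\LL$. By (C1) and Lemma~\ref{lattices}, the group $V'\otimes\LL$ permutes all charges with values in $\LL$ transitively. Since it fixes $\varphi'$, all of them occur, and so $e_{j,\LL}\varphi'\neq0$. The projection from $\varphi$ to $\varphi'$ commutes with $e_{j,\LL}$, because $H$ is orthogonal to the $V_a$. Hence, $e_{j,\LL}\varphi\neq0$.
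\end{proof}

\section{Homological stability}\label{stability}

In this section, we prove the following precise form of Theorem~\ref{thm-stable}.

\begin{proposition}\label{vanishing}
If $\kappa\geq1$ and $d\geq a(r,G)\kappa$, then $H^i(U;L/L_0)=0$ for $i<\kappa$.
\end{proposition}

We take $k=(5\nu+2)\kappa$, so that (\ref{size}) holds.

\subsection*{The diagram of plants}
A \emph{state} is a pair $\sigma=(J',J'')$ of subsets of $\{1,\ldots,k\}$ whose \emph{support} $J=J'\cup J''$ has at least $k-\kappa$ elements. States are ordered by inclusion in both entries. The plants in $J''\setminus J'$ are called \emph{free}.

Let $Y'_\sigma\subset Y_J$ be the closed subvariety where the plants in $J'$ are closed. Let $Y''_\sigma\subset Y_J$ be the open subvariety where the plants in $J''$ are dispersed. We define
$$
N_\sigma=Y'_\sigma\ori_{Y_J}T(Y''_\sigma).
$$
Its points are chains $y'\leftarrow y''\leftarrow u$. A plant in $J'\cap J''$ is thus closed at $y'$ and has just begun to disperse at $y''$.

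Let $R_\sigma\subset\Lambda$ be the sum of the vanishing lattices of the plants in $J'$, taken at $y'$, and of the vanishing lattices at all roots of the free plants, taken at $y''$. On $N_\sigma$, we consider the local system
\begin{equation}\label{system}
\cL_\sigma=\bigoplus_{(\LL_j)_{j\in J''}}\Bigl(\prod_{j\in J''}e_{j,\LL_j}\Bigr)\bigl(L/L_{R_\sigma}\bigr).
\end{equation}
The projectors act on the quotient, because the lattices of the seeds lie in $R_\sigma$.

For $\sigma\leq\tilde\sigma$, the face maps give a morphism $N_{\tilde\sigma}\to N_\sigma$ over $U$, and on $N_{\tilde\sigma}$ we have $R_\sigma\subset R_{\tilde\sigma}$. The quotient map, followed by the additional projectors, maps the pullback of $\cL_\sigma$ to $\cL_{\tilde\sigma}$. These maps are compatible with composition. We obtain a diagram of complexes and a map
\begin{equation}\label{augmentation}
R\Gamma(U;L/L_0)\to\holim_\sigma R\Gamma(N_\sigma;\cL_\sigma).
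\end{equation}
Our aim is to show that the target has no cohomology below degree $\kappa$.

Let $\cK_\sigma$ be the derived direct image of $\cL_\sigma$ on $Y'_\sigma$. Locally, it is obtained by forming $K(\cL_\sigma)$ on $Y''_\sigma$, taking the direct image to $Y_J$, and restricting to $Y'_\sigma$. Let $Y^*_\sigma\subset Y'_\sigma$ be the open set where the free plants are dispersed and the residual polynomial defines a smooth curve.

\begin{lemma}\label{open-part}
We have $R\Gamma(N_\sigma;\cL_\sigma)=R\Gamma(Y^*_\sigma;\cK_\sigma)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{product}, $\cK_\sigma$ is locally the smooth pullback of a sum of external tensor products, with one factor for each $\beta$. If $\beta$ is not a root of a plant, the factor is a direct image from $U^\beta$ to $W^\beta$. If $\beta$ is a root of a free plant, it is a direct image from the dispersed part of $Y^\beta$. By the K\"unneth formula, $\cK_\sigma$ is the direct image of its restriction to $Y^*_\sigma$.
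\end{proof}

\subsection*{Many closed plants}
Fix $J'\subset J$, and let $J''$ range over the sets with $J\setminus J'\subset J''\subset J$. Then $Y^*_\sigma$ and $R_\sigma$ do not change, and the complexes $\cK_\sigma$ form a cube of dimension $|J'|$.

\begin{lemma}\label{closed}
On $Y_\sigma^*$, the total fiber of this cube is concentrated in degrees at least $|J'|$.
\end{lemma}

\begin{proof}
We compute a stalk. For different $\beta$, the finite groups generated by $\Gamma_\beta$ and $w(\Lambda_\beta\otimes\GG)$ commute, and they preserve $L_{R_\sigma}$. Write $L/L_{R_\sigma}$ as a sum of tensor products $\bigotimes_\beta Q_\beta$ of irreducible representations of these groups. Each $Q_\beta$ is a summand of $L$.

By Lemma~\ref{product}, the total fiber is a corresponding sum of tensor products of complexes in nonnegative degrees. For $j\in J'$ and $\beta=\tau_j$, the factor is the fiber of a map from $R\Gamma(U^\beta;Q_\beta)$ to the cohomology of a tube with coefficients in $\bigoplus_\LL e_{j,\LL}Q_\beta$. By Proposition~\ref{zeroth}, this map is injective on $H^0$. So each of these $|J'|$ factors is concentrated in positive degrees.
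\end{proof}

\subsection*{Many free plants}

\begin{lemma}\label{free}
If $\sigma$ has at least $5\nu\kappa$ free plants, then $H^i(N_\sigma;\cL_\sigma)=0$ for $i<\kappa$.
\end{lemma}

\begin{proof}
We treat one summand $\cL$ of (\ref{system}), and we work over $Y^*=Y^*_\sigma$, using Lemma~\ref{open-part}. Some Lagrangian $\LL$ is assigned to at least $5\kappa$ free plants. Let $S_0$ be the set of their seeds, and put $A=A_\LL$.

\emph{Step 1: Removing the local cohomology at most seeds.} By Lemma~\ref{reduction}, the local monodromy at a seed in $S_0$ acts trivially on $\cL$. For $S\subset S_0$, we may therefore extend $\cL$ as a local system to those chains whose last curve is smooth except possibly near the seeds in $S$. Let $\cK^S$ be the direct image of this extension on $Y^*$. We have to compute the cohomology of $\cK^\emptyset$.

The $\cK^S$ form a cube. Hence, $\cK^\emptyset$ has a finite filtration whose graded pieces are indexed by the subsets $S_1\subset S_0$, the piece for $S_1$ being the total cofiber of $(\cK^{S_0\setminus S_2})_{S_2\subset S_1}$. By Lemma~\ref{product}, each seed $\beta\in S_1$ contributes the cone of $E\to R\Gamma(U^\beta;E)$ as a tensor factor to the stalks of this piece. So the piece is concentrated in degrees at least $|S_1|$, and only those with $|S_1|<\kappa$ matter. It thus suffices to show that
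\begin{equation}\label{goal}
H^i(Y^*;\cK^S)=0\qquad\text{for }i<2\kappa\text{ and }|S_0\setminus S|<\kappa.
\end{equation}
Fix such an $S$. At least $4\kappa$ plants have all their seeds in $S$.

\emph{Step 2: An explicit model.} Let $f_S=\prod_{s\in S}(t-s)$. By Lemma~\ref{product}, the stalks of $\cK^S$ do not change if we use only those chains whose last member is of the form $f_S*F'$ with $F'\in U_{d-|S|}$. Indeed, at each seed in $S$, this replaces one strictly local scheme with constant coefficients by another.

The last curve $C_0$ of such a chain has the normalization $C'=C_{F'}$. We apply Lemma~\ref{reduction} to the sum $R$ of the vanishing lattices of the seeds in $S$. Here, $R^\perp=H^1(C_0;\Z/n)$ and $\Lambda'=H^1(C';\Z/n)$. To lift a class $v\in H^1(C';A)$ to $C_0$ means to identify, for each $s\in S$, the $r$ fibers of the torsor $v$ above $s$. It follows that the image in $L$ of the $\LL$-projectors of the seeds in $S$ is
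\begin{equation}\label{model}
\bigoplus_{v\in H^1(C';A)}L'_{\LL,v}\otimes\bigotimes_{s\in S}\rho_{v,s}.
\end{equation}

The factor $\rho_{v,s}$ is the following local system in the variable $s$. Let $s$ be the $a$-th seed of its plant, and put $v_a=(c_{\LL,a},v)\in H^1(C';\Z/n)$. Consider the curve of ordered pairs of distinct points in a fiber of $C'\to\PP^1$, with its projections $p_1,p_2$ to $C'$. Then $\rho_{v,s}$ is the direct image to the base of the rank one system defined by $\psi$ and $p_1^*v_a-p_2^*v_a$.

\emph{Step 3: Moving the seeds.} Let $\mathrm{pr}\colon Y^*\to B$ be the smooth surjection which forgets the seeds in $S$. The chains of Step~2 are pulled back along this map from chains over $B$ which end in $F'$.

By noetherian induction on $B$, it is enough to prove (\ref{goal}) for the $!$-restriction of $\cK^S$ to the preimage of a dense open subset of any irreducible subvariety of $B$. By generic base change \cite[Th.~finitude]{SGA4h}, we may check this on the fiber over the geometric generic point $b$ of the subvariety. This fiber is $\PConf_S(\Sigma)$, where $\Sigma\subset\A^1$ is the complement of the branch points of the residual polynomial and of the remaining roots of the plants. The residual polynomial defines an \'etale cover $\pi\colon C_\Sigma\to\Sigma$.

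We consider the chains which specialize to this fiber. Along $\Sigma$, the curves $C'$ form a family of \'etale covers with special member $C_\Sigma$. By local acyclicity, a class $v$ has a restriction $v_\Sigma\in H^1(C_\Sigma;A)$. The system $\rho_{v,s}$ is pulled back from the system $\rho_{v_\Sigma,s}$ on $\Sigma$ which is defined by the same recipe. (A torsor is determined by its class up to a twist from the base, and such a twist cancels in $p_1^*-p_2^*$.)

At a point of $Y^*$, the lattice $R_\sigma$ is the sum of the vanishing lattices of \emph{all} singular points. Hence, $R_\sigma\otimes A$ is the kernel of the restriction from $\Lambda\otimes A$ to $H^1(C_\Sigma;A)$. The terms of (\ref{model}) with $v_\Sigma=0$ therefore lie in $L_{R_\sigma}$. So $\cL$ is a subquotient, and by semisimplicity a summand, of a local system
$$
\bigoplus_{v_\Sigma\neq0}\mathrm{pr}^*\mathcal Q_{v_\Sigma}\otimes\bigl(\boxtimes_{s\in S}\,\rho_{v_\Sigma,s}\bigr).
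$$
By smooth base change and the projection formula, the second factor passes through the direct images and the $!$-restriction. On the fiber, our complex is thus a summand of a sum of systems $\boxtimes_s\rho_{v_\Sigma,s}$, each tensored with a complex of vector spaces in nonnegative degrees.

Let $v_\Sigma\neq0$. Since the $c_{\LL,a}$ generate $\LL$, there is an index $a$ such that $\alpha=(c_{\LL,a},v_\Sigma)$ is nonzero. We claim that $\rho_{v_\Sigma,s}$ has no nonzero global sections if $s$ is the $a$-th seed of a plant. The curve of ordered pairs is connected by Lemma~\ref{generic}(ii), so otherwise we would have $p_1^*\alpha=p_2^*\alpha$. Applying the transfer along $p_1$, we would get
$$
(r-1)\alpha=\pi^*\pi_*\alpha-\alpha.
$$
But $\pi_*\alpha$ is the restriction of the transfer of $v_a$, which lies in $H^1(\PP^1;\Z/n)=0$. So $r\alpha=0$, which is impossible as $r$ is prime to $n$.

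Thus, at least $4\kappa$ of the systems $\rho_{v_\Sigma,s}$ have no sections. Now (\ref{goal}) follows from Lemma~\ref{configurations}.
\end{proof}

\begin{corollary}\label{target}
The target of (\ref{augmentation}) has no cohomology in degrees less than $\kappa$.
\end{corollary}

\begin{proof}
Let $X_J$ be the homotopy limit over the states whose support contains $J$. The target is $\holim_JX_J$, so it suffices to prove the claim for each $X_J$.

The indexing poset of $X_J$ is a product over the plants. For $j\notin J$, the factor has a least element, so we may restrict to the states with support exactly $J$. For $j\in J$, the factor is
$$
(j\in J'\text{ only})\longrightarrow(j\in J'\cap J'')\longleftarrow(j\in J''\text{ only}).
$$
A homotopy pullback is an extension of its right-hand term by the fiber of its left-hand arrow. Consequently, $X_J$ has a finite filtration whose graded pieces are the derived sections of the total fibers in Lemma~\ref{closed}, one for each $J'\subset J$.

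If $|J'|\geq\kappa$, we apply Lemmas~\ref{open-part} and~\ref{closed}. Otherwise, each term of the cube has at least $k-2\kappa=5\nu\kappa$ free plants, and we apply Lemma~\ref{free}.
\end{proof}

\subsection*{The proof}

\begin{proof}[Proof of Proposition~\ref{vanishing}]
On $T(O_{\{j\}})$, the vanishing lattice $\Lambda_j$ at $\tau_j$ is a local subsystem of $\Lambda$, since the number of branches and the $\delta$-invariant there are constant. For $z\in Z$, put $R(z)=\sum_{j\in J(z)}\Lambda_j$. This sum is direct, and Lemma~\ref{direct} applies to it. Both facts can be checked after generizing $z$ to the generic point of $Z$, where the normalization of the curve is connected and of genus at least $\nu$.

The spaces $L_{R(z)}/L_0$ form a subsheaf $\cL'$ of $L/L_0$ on $T(Z)$. We denote the quotient by $\cL''$. For $I\neq\emptyset$, let $\cL_I$ be the local system on $T(O_I)$ spanned by those lines $L_{\LL,v}$ for which $v\in\bigoplus_{j\in I}\Lambda_j\otimes A_\LL$ has no zero component. It is $\Gm$-equivariant. By Lemma~\ref{direct},
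$$
K(\cL')=\bigoplus_{I\neq\emptyset}\iota_{I!}K(\cL_I).
$$
Let $i<\kappa$. By Proposition~\ref{connectivity}(i) and (ii), both maps in
\begin{equation}\label{injection}
H^i(U;L/L_0)\to H^i(Z^\circ;K(L/L_0))\to H^i(Z^\circ;K(\cL''))
\end{equation}
are injective.

On the other hand, consider a state $\sigma=(J,\emptyset)$. The tube of $O_J\cap Z^\circ$ maps to $N_\sigma$ by sending $z\leftarrow u$ to $z\leftarrow z\leftarrow u$. We have $R_\sigma\subset R(z)$, so the pullback of $\cL_\sigma=L/L_{R_\sigma}$ maps to $\cL''$. These maps are compatible as $J$ varies. By Proposition~\ref{connectivity}(iii), the composite (\ref{injection}) therefore factors through (\ref{augmentation}). By Corollary~\ref{target}, it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-stable}]
The definitions of $L$ and $L_0$ also make sense over the ring of Witt vectors of $E$, and $L/L_0$ is then free by Lemma~\ref{direct}. By Nakayama's lemma, Proposition~\ref{vanishing} holds for these coefficients, and thus for $\overline\Q_\lambda$. Take $\kappa=i+1$.

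The direct image of the constant sheaf on $X$ is a summand of $L$. It is the sum of the constant sheaf and of a local system without invariants. As $L_0$ is constant, the second summand is a summand of $L/L_0$, so its $i$-th cohomology vanishes.
\end{proof}

\section{Application}\label{application}

We now work over a finite field $\F_q$ of admissible characteristic, with $\overline\Q_\lambda$-coefficients. We put $N=\dim W$ and write $Q=q^m$ for a varying power of $q$. The letter $C$ and all implied constants depend only on $r$ and $G$, and $C$ may change from line to line.

\subsection*{Point counts}
Say that a function of $m\geq1$ has \emph{length} at most $B$ if it is a sum of at most $B$ terms $\pm\alpha^m$ with $\alpha\in\overline\Q_\lambda^\times$. We use the following bound.

\begin{theorem*}[\textsc{Wan--Zhang}, \cite{WZ}]
If a closed subvariety of $\A^e$ is defined by polynomials of degree at most $D$, the sum of its compactly supported $\lambda$-adic Betti numbers is less than $3(24D+12)^e$.
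\end{theorem*}

\begin{lemma}\label{length}
Put $\Pi(Q)=\prod_{i=1}^{r|G|}(Q^i-1)$. The functions
$$
\#U(\F_Q)\qquad\text{and}\qquad\Pi(Q)\sum_{F\in U(\F_Q)}\#\Hom(\Cl(F),G)
$$
have length at most $C^d$. Moreover, $\#U(\F_q)\geq C^{-d}q^{N-1}$.
\end{lemma}

\begin{proof}
Consider a variety in $O(d)$ coordinates which is defined by equations of degree $O(1)$ and by $O(1)$ open conditions of the following kind: a given list of $O(1)$ binary forms $P_i$ has no common zero. We assume that the $P_i$ have degree $O(d)$ and that their coefficients are polynomials of degree $O(1)$ in the coordinates.

For a suitable $D=O(d)$, such a condition holds if and only if the map $(u_i)\mapsto\sum u_iP_i$ to the forms of degree $D$ is surjective. This is the case if and only if $t_0^D$ and $t_1^D$ lie in its image. Adjoining preimages of these two forms as new coordinates multiplies the number of points by a fixed power of $Q$. The result is a closed subvariety of $\A^{O(d)}$ with equations of degree $O(1)$. By the theorem of Wan and Zhang, the number of points of the original variety has length at most $C^d$.

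Taking minors, we may also allow the condition that a map between split vector bundles on $\PP^1$ has maximal rank everywhere, if the ranks are $O(1)$ and the summands have degree $O(d)$. Smoothness of $C_F$ is such a condition: it says that the homogeneous partial derivatives of $F$ generate the unit ideal of the bundle of algebras $\cO_{C_F}$. This proves the first claim.

Next, $\#\Hom(\Cl(F),G)$ is the number of Frobenius-fixed points of $H^1(C_{F,\overline\F_Q};G)$. It is also the number of $G$-torsors $\tilde C\to C_F$ over $\F_Q$, each weighted by $1/|G|$. The direct image $\cA$ of $\cO_{\tilde C}$ on $\PP^1$ has rank $r|G|$ and degree $O(d)$, and it has no summand of positive degree. So there are only $d^{O(1)}$ possible splitting types.

For a fixed bundle $\cA$, let $X_\cA$ be the variety of the following data: a point $F\in U$, the structure of a commutative algebra on $\cA$, an action of $G$ on this algebra, and a $G$-invariant section $x$ of $\cA(d)$ with $F(x)=0$. We impose two open conditions. The induced map $\cO_{C_F}\to\cA$ is injective on every fiber over $\PP^1$. For every nontrivial $\gamma\in G$, the map $\cA\otimes\cA\to\cA$, $a\otimes b\mapsto a(\gamma b-b)$, is surjective. These conditions say that $G$ acts freely with quotient $C_F$. The variety $X_\cA$ is of the kind considered above, and
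$$
\sum_{F\in U(\F_Q)}\#\Hom(\Cl(F),G)=\sum_\cA\frac{\#X_\cA(\F_Q)}{\#\Aut(\cA)(\F_Q)}.
$$
The quotient $\Pi(Q)/\#\Aut(\cA)(\F_Q)$ is a power of $Q$ times a Gaussian multinomial coefficient of length $O(1)$. This proves the second claim.

Finally, $U(\F_q)$ contains $x^r+F_r$ for any squarefree $F_r$ of degree $rd$. By the above, smoothness is the surjectivity of a matrix of size $O(d)$ with entries of degree $O(1)$. One of its maximal minors is a nonzero function on $\F_q^N$ of degree $D'=O(d)$ which vanishes outside $U$. By the minimum distance of Reed--Muller codes \cite{KLP}, such a function is nonzero at no fewer than $q^{N-1-D'/(q-1)}$ points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-moments}]
Let $\kappa=\lfloor d/a(r,G)\rfloor\geq 1$. At a point $F\in U(\F_Q)$, the trace of Frobenius on $L$ is $\#\Hom(\Cl(F),G)$.

Frobenius acts on $\Lambda$ as a similitude with multiplier $Q^{\pm1}$. It fixes the delta function at $0$, so it permutes the basis $(\theta_\LL)$ of $L_0$. In terms of (\ref{lagrangians}), it sends $(G',b)$ to $(G',Q^{\pm1}b)$. Its trace on $L_0$ is therefore
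$$
\mu(Q)=\sum_{G'\subset G}\#(\wedge^2G')[Q-1].
$$
Consider
$$
S(Q)=\sum_{F\in U(\F_Q)}\bigl(\#\Hom(\Cl(F),G)-\mu(Q)\bigr).
$$
This is the alternating trace of Frobenius on the compactly supported cohomology of $L/L_0$. By Proposition~\ref{vanishing} and Poincar\'e duality, this cohomology vanishes in degrees above $2N-\kappa$. The sheaf has finite monodromy, so by \cite{Del}, $S(Q)$ is a sum of terms $\pm\alpha^m$ with $|\alpha|\leq q^{N-\kappa/2}$.

By Lemma~\ref{length}, the function $\Pi(Q)S(Q)$ has length at most $C^d$. The functions $m\mapsto\alpha^m$ are linearly independent. Hence, after cancellation, $\Pi(Q)S(Q)$ is a sum of at most $C^d$ terms with $|\alpha|\leq q^{\deg\Pi+N-\kappa/2}$. Taking $m=1$ and using the lower bound for $\#U(\F_q)$, we obtain
$$
\frac{|S(q)|}{\#U(\F_q)}\leq C^dq^{1-\kappa/2}.
$$
For $q$ large in terms of $r$ and $G$, the right-hand side is at most $q^{2-d/(4a(r,G))}$.

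The same holds for every nontrivial subgroup of $G$, and there is nothing to prove for the trivial one. Since $\#\Hom(\Cl(F),G)=\sum_{G'\subset G}\#\Sur(\Cl(F),G')$, the theorem follows by M\"obius inversion.
\end{proof}

By \cite[Prop.~8.3]{EVW}, a probability measure on finite abelian $\ell$-groups is as close as we like to the Cohen--Lenstra measure at a given group, provided that finitely many of its moments are close enough to $1$. This gives:

\begin{corollary}\label{distribution}
Let $\ell\nmid2r$ be a prime and $A$ a finite abelian $\ell$-group. Consider the upper and the lower limit, as $d\to\infty$, of the proportion of $F\in U_d(\F_q)$ for which the $\ell$-part of $\Cl(F)$ is isomorphic to $A$. As $q\to\infty$ through prime powers of admissible characteristic with $q\not\equiv0,1\bmod\ell$, both limits tend to
$$
\frac1{\#\Aut(A)}\prod_{i\geq1}(1-\ell^{-i}).
$$
\end{corollary}

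\subsection*{Outlook}
We close with three questions which our method leaves open.
\begin{itemize}
\item[-] What are the moments for groups of even order? In view of \cite{BHS} and \cite{Sia}, they should differ from those of Theorem~\ref{thm-moments}. One would need versions of Propositions~\ref{transvections} and~\ref{zeroth} which take a theta characteristic into account.
\item[-] Does Theorem~\ref{thm-moments} hold for odd primes dividing $r$? This hypothesis is used only at the end of the proof of Lemma~\ref{free}.
\item[-] Do the heuristics hold for smooth plane curves of growing degree $d$? There, the space of curves has dimension of order $d^2$, so a stable range which is linear in $d$ would not suffice for the argument above.
\end{itemize}

\end{document}
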